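\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{algo}[thm]{Algorithm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^d}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\Hd}{\mathcal H^{d-2}}
\newcommand{\ee}{\mathfrak e}
\newcommand{\dd}{\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sA}{\mathsf A}
\newcommand{\sS}{\mathsf S}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}

\title{Thresholding in codimension two beyond singularities:\\ convergence to Brakke flow}
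\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the thresholding scheme for circle-valued maps on the flat torus of dimension $d\ge3$. Laux and Yip showed that its energy cannot concentrate away from a given codimension two mean curvature flow, as long as that flow is smooth. We prove convergence for all times, assuming only that the initial energy is of order $|\log h|$, where $h$ is the time step. Along a subsequence, the normalized energy converges to the sum of a smooth part, governed by the heat equation, and a rectifiable Brakke flow of codimension two. Away from this flow we obtain $C^1$ estimates. For data modeled on a smooth submanifold, the limit is the classical flow with multiplicity one until the first singular time. The proof rests on an exact Gaussian monotonicity formula for the discrete scheme and on a clearing-out theorem derived from it.
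\end{abstract}

\section{Introduction}

\subsection{Motivation}

The thresholding scheme of Merriman, Bence and Osher \cite{MBO} computes mean curvature flow by alternating the linear heat equation with a pointwise projection. Ruuth, Merriman, Xin and Osher \cite{RMXO} adapted it to filaments by projecting onto the unit circle. With $G_h$ the heat kernel at time $h$, one step reads
\[
u^n=\frac{G_h*u^{n-1}}{|G_h*u^{n-1}|},\qquad u^{n-1}\colon\T\to\Sone .
\]
The moving object is the set of codimension two around which $u^n$ winds. It is never parametrized, so the computation simply continues when filaments collide, reconnect or disappear.

The only convergence theorem for this motion that we know of is due to Laux and Yip \cite[Theorem 2.2]{LY}, and it stops before any such event. It assumes that a smooth flow $\Gamma_t$ is given and that the data are adapted to $\Gamma_0$. It concludes that the energy stays bounded away from $\Gamma_t$, and that the approximations converge there, weakly at the level of gradients, to a harmonic map heat flow. This leaves three questions. What does the scheme compute after the first singular time? Does the energy really concentrate on all of $\Gamma_t$? Is the convergence away from $\Gamma_t$ strong? The last two are posed in \cite[\S2.2]{LY}.

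We answer all three. Theorem \ref{thm:main} shows that, for arbitrary data of logarithmic energy, the concentrated part of the energy moves by mean curvature in the sense of Brakke for all times. No reference flow and no convergence of energies is assumed. Theorem \ref{thm:smooth} identifies the limit with the classical flow while the latter exists.

\subsection{Idea of proof}

The first ingredient is a monotonicity formula. In the self-similar variables of a space-time point, the heat semigroup becomes the Ornstein--Uhlenbeck semigroup $Q_s$, which is self-adjoint for the Gaussian measure. The scheme becomes thresholding for $Q_s$, with a step size $s$ that grows as the point is approached. The energy $s^{-1}\langle U,(1-Q_s)U\rangle$ decreases under a thresholding step, and it also decreases when $s$ grows. Laux and Yip proved both facts for the heat semigroup on the torus. Used together in Gaussian space, they give a discrete analogue of the formulas of Struwe \cite{St} and Huisken \cite{Hu}, with no error term.

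The second ingredient is clearing-out: where the energy is a small multiple of $|\log h|$, there are no vortices. We show that the Gaussian energy at a given scale is at most $C(1+\Lambda)$ times its rate of decay in the logarithm of the scale, where $\Lambda$ bounds the energy at nearby centers. A barrier argument turns this into decay by a power of $h$.

The third ingredient is Brakke's inequality with its sharp constant. The projection $u^{n+1}$ maximizes the scalar product with $G_h*u^n$ at every point. We compare it with $u^{n-1}$, transported for time $2h$ along an arbitrary vector field. The resulting inequality is linear in the energy density and the stress tensor, so it survives weak limits. The vector field is optimized afterwards.

\subsection{Related work}

For a single hypersurface, convergence of thresholding was proved by comparison arguments in \cite{Ev,BG}. Esedo\u glu and Otto \cite{EO} found its minimizing movements structure. On this basis Laux and Otto \cite{LO} derived Brakke's inequality for networks of hypersurfaces, assuming convergence of the energies. Fuchs and Laux \cite{FL} verified that assumption for mean convex sets. The variational structure for vector-valued states appears in \cite{LY,OW}. Koch, Melcher and S\"uli \cite{KMS} treat the half-harmonic map flow with finite energy, and Solci \cite{So} studies nonlocal vortex energies in the static case.

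Our model is the theory of the parabolic Ginzburg--Landau equation. Smooth flows were treated in \cite{Lin,JS99}. Ambrosio and Soner \cite{AS97} obtained Brakke flows under a lower density bound, and Bethuel, Orlandi and Smets \cite{BOS} proved that bound. Theorem \ref{thm:main} is a counterpart of the results of \cite{BOS} for the discrete scheme. See \cite{Co} for the equation on manifolds, and \cite{Il93,LT,PPS} for Allen--Cahn and Higgs models. These theorems do not apply to thresholding, whose iterates solve none of these equations.

Several of our arguments are borrowed. The Hodge decomposition of a modified current comes from \cite{BBO,BOS}, and the idea of bounding a heat potential of the bad set by the monotonicity formula comes from \cite{BOS}. The passage from a stress tensor to a rectifiable varifold follows \cite{AS97}. The time regularity of the Jacobians is a variant of an estimate of Sandier and Serfaty \cite{SS}. De Gennaro and Stuvard \cite{DS} recently proved that the Almgren--Taylor--Wang scheme for hypersurfaces converges to a Brakke flow. They obtain Brakke's inequality by duality from a transported competitor, and our third ingredient implements the same principle for thresholding.

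\subsection{Structure of the paper}

Section \ref{sec:results} contains the theorems, comments on them, and the intermediate statements. These statements and Theorem \ref{thm:main} are proved in Section \ref{sec:proofs}. Section \ref{sec:smooth} treats smooth flows. The appendix provides initial data of multiplicity one.

\section{Mean curvature flow of the vorticity set}\label{sec:results}

Let $d\ge3$ and $\T=\R^d/\mathbb Z^d$. Functions and measures on $\T$ are also regarded as periodic objects on $\R^d$. We write
\[
G_t(z)=(4\pi t)^{-d/2}e^{-|z|^2/4t},\qquad P_tf=G_t*f .
\]
We identify $\R^2$ with $\mathbb C$ and put $a\times b=a_1b_2-a_2b_1$. The Jacobian of an $\R^2$-valued map is the $2$-form $Jf=\dd f_1\wedge\dd f_2=\frac12\dd(f\times\dd f)$. We view it as the current $\zeta\mapsto\int Jf\wedge\zeta$. The mass measure of a current $\cJ$ is $\|\cJ\|$, and $[\Gamma]$ is the current of integration over $\Gamma$.

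\subsection{Main result}

\begin{algo}[\cite{RMXO}]
Fix $h>0$ and a measurable $u^0\colon\T\to\Sone$. For $n\ge1$:
\begin{enumerate}
\item Diffusion: $v^n:=P_hu^{n-1}$.
\item Projection: $u^n:=v^n/|v^n|$, with any measurable choice of unit vectors where $v^n=0$.
\end{enumerate}
\end{algo}

The thresholding energy of \cite{LY} is
\[
E_h(u)=\frac1h\int(1-u\cdot P_hu)\,dx=\frac1{2h}\iint G_h(z)\,|u(x+z)-u(x)|^2\,dz\,dx .
\]
The initial data may depend on $h$. Our only standing assumption is
\begin{equation}\label{eq:data}
E_0:=E_h(u^0)\le M|\log h|
\end{equation}
for some fixed $M$. We set
\[
\rho_n:=|v^n|,\qquad \ee_n:=\frac{1-\rho_n}{h},\qquad \ell:=\pi|\log h| ,
\]
and for $t\in[nh,(n+1)h)$,
\[
u^h(t):=u^n,\qquad v^h(t):=v^{n+1},\qquad \mu^h_t:=\ell^{-1}\ee_{n+1}\,dx .
\]

\begin{defn}[\cite{Br}]
Radon measures $(\nu_t)_{t>0}$ on $\T$ form a \emph{rectifiable Brakke flow of codimension two} if the following holds. For a.e.\ $t$, the measure $\nu_t$ is $(d-2)$-rectifiable. There is a normal vector field $H\in L^2(d\nu_t\,dt)$ such that, for a.e.\ $t$ and all $X\in C^1(\T;\R^d)$,
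\[
\int\Pi:DX\,d\nu_t=-\int H\cdot X\,d\nu_t ,
\]
where $\Pi$ is the projection onto the approximate tangent plane. For all $0<t_1<t_2$ and all smooth $\phi\ge0$,
\begin{equation}\label{eq:brakke}
\int\phi\,d\nu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+\nabla\phi\cdot H-\phi|H|^2\big)\,d\nu_t\,dt .
\end{equation}
\end{defn}

A \emph{cylinder} is a set $B_r(x)\times(t_1,t_2)$ with $r<\frac12$ and $t_2-t_1<1$. A function is \emph{caloric} if it solves the heat equation.

\begin{thm}\label{thm:main}
Assume \eqref{eq:data}. Every sequence $h\downarrow0$ has a subsequence along which $\mu_t^h$ converges weakly to a measure $\mu_t$ for every $t\ge0$, and the following statements hold.
\begin{enumerate}[(i)]
\item \emph{Decomposition.} There are a relatively closed set $\Sigma\subset\T\times(0,\infty)$ and a smooth, curl-free, caloric vector field $b$ on $\T\times(0,\infty)$ such that, for every $t>0$, the slice $\Sigma_t$ has finite $\Hd$-measure and
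\[
\mu_t=|b(\cdot,t)|^2\,dx+\nu_t,\qquad \nu_t:=\mu_t\llcorner\Sigma_t .
\]
\item \emph{Motion.} The family $(\nu_t)_{t>0}$ is a rectifiable Brakke flow of codimension two. For a.e.\ $t$ we have $\nu_t=\vartheta_t\,\Hd\llcorner\Sigma_t$ with $\vartheta_t\ge\eta$, where $\eta>0$ depends only on $d$.
\item \emph{Phase.} Let $\cC$ be a cylinder compactly contained in $(\T\times(0,\infty))\setminus\Sigma$. For small $h$ there is a real caloric function $\Phi^h$ on $\cC$ such that
\begin{equation}\label{eq:phase}
|u^n-e^{i\Phi^h}|+|\nabla u^n-\nabla e^{i\Phi^h}|+\big|\ee_n-|\nabla\Phi^h|^2\big|\le C\sqrt h\,|\log h|^3
\end{equation}
at all points $(x,nh)\in\cC$, and $\ell^{-1/2}\nabla\Phi^h\to b$ uniformly. If $\ell\int\!\!\int_\cC d\mu^h_t\,dt$ stays bounded, then along a further subsequence $u^h\to e^{i\Phi}$ and $\nabla u^h\to\nabla e^{i\Phi}$ locally uniformly in $\cC$, with $\Phi$ caloric.
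\item \emph{Vorticity.} For every $t\ge0$, $\frac1\pi Jv^h(t)$ converges in the sense of distributions to an integral $(d-2)$-cycle $\cJ_t$. We have $\|\cJ_0\|\le\mu_0$ and $\|\cJ_t\|\le\nu_t$ for $t>0$. For all smooth $(d-2)$-forms $\zeta$,
\[
|\cJ_t(\zeta)-\cJ_s(\zeta)|\le C\|\dd\zeta\|_\infty|t-s|^{1/2}.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:smooth}
In the setting of Theorem \ref{thm:main}, let $(\Gamma_t)_{t\in[0,T)}$ be a smooth mean curvature flow of closed embedded $(d-2)$-dimensional submanifolds of $\T$, and suppose that $\spt\mu_0\subset\Gamma_0$. Then for $0<t<T$:
\begin{enumerate}[(a)]
\item $b=0$, $\Sigma_t\subset\Gamma_t$ and $\mu_t\le C(t)\,\Hd\llcorner\Gamma_t$.
\item If $\Gamma_0$ is oriented and $\cJ_0=[\Gamma_0]$, then $\cJ_t=[\Gamma_t]$, $\Sigma_t=\Gamma_t$ and $\mu_t\ge\Hd\llcorner\Gamma_t$.
\item If, in addition to the hypothesis of (b), $\mu_0=\Hd\llcorner\Gamma_0$, then $\mu_t=\Hd\llcorner\Gamma_t$.
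\end{enumerate}
\end{thm}

\subsection{Remarks about the main result}

(1) Data that are well prepared in the sense of \cite[Definition 2.5]{LY} satisfy \eqref{eq:data} and $\spt\mu_0\subset\Gamma_0$. For such data the energy is locally bounded off $\Gamma_t$ by \cite[Proposition 2.6]{LY}. Hence Theorem \ref{thm:main}(iii) improves the weak convergence of gradients proved there to locally uniform convergence. For data of winding number one, Theorem \ref{thm:smooth}(b) is the lower bound asked for in \cite[\S2.2]{LY}.

(2) The density used in \cite{LY} is $\tilde\ee_n=h^{-1}(1-u^n\cdot P_hu^n)$. Pointwise $\tilde\ee_n\ge\ee_{n+1}$, and $\int\tilde\ee_n\le\int\ee_n$ by Lemma \ref{lem:basic}. So our lower bounds apply to $\tilde\ee_n$ at all times. The two normalized densities have the same limit at each $t>0$ where the nonincreasing function $\mu_t(\T)$ is continuous.

(3) Part (iv) prevents the Brakke flow from vanishing suddenly while it carries vorticity, as in Ilmanen's enhanced motions \cite{Il94}. Suppose that $\mu_0=\|\cJ_0\|$. Since $\mu_t(\T)\le\mu_0(\T)$ and mass is lower semicontinuous, $\nu_t\rightharpoonup\mu_0$ and $\|b(\cdot,t)\|_{L^2}\to0$ as $t\downarrow0$. So $b=0$, and the whole limit is a Brakke flow starting from $\mu_0$. In general $b$ cannot be dropped: the maps $e^{ip\cdot x}$ with $p\in2\pi\mathbb Z^d$ and $|p|^2\sim|\log h|$ are fixed points of the scheme.

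(4) We do not claim that $\vartheta_t$ is an integer in general. The analogous statement fails for stationary Ginzburg--Landau solutions \cite{PS}. Nor do we prove uniqueness after singularities, or a rate for the position of the vorticity set.

\subsection{Main propositions and lemmas}

The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\T)$ or to $L^2$ of the Gaussian measure, according to context. The notation $A\lesssim B$ means $A\le CB$. Constants never depend on $h$ or $n$. In Lemma \ref{lem:mono} and Propositions \ref{prop:key} and \ref{prop:clear} they depend only on $d$. Elsewhere they may also depend on $M$, on test functions and on compact subsets of space-time.

The first lemma collects elementary estimates. Its first inequality is \cite[Lemma 2.4]{LY}.

\begin{lem}\label{lem:basic}
For $n\ge1$,
\begin{gather}
E_h(u^n)+\tfrac1h\|P_{h/2}(u^n-u^{n-1})\|^2\le E_h(u^{n-1}),\qquad E_h(u^n)\le\int\ee_n\le E_h(u^{n-1}),\label{eq:diss}\\
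\|v^n-u^n\|^2\le\|v^n-u^{n-1}\|^2\le hE_0,\label{eq:close}\\
|\nabla v^n|^2\le\frac{1-\rho_n^2}{2h}=\ee_n-\frac{(1-\rho_n)^2}{2h}.\label{eq:grad}
\end{gather}
\end{lem}

The matrix field
\[
A_n:=-u^n\cdot\nabla^2v^n
\]
plays the role of $\nabla u\otimes\nabla u=(\partial_iu\cdot\partial_ju)_{ij}$.

\begin{lem}[Discrete Brakke inequality]\label{lem:brakke}
We have $\int|A_n|\lesssim E_0$. If $\phi\ge0$ and the vector field $\xi$ are smooth on $\T$ and $h$ is small, then for $n\ge1$
\begin{equation}\label{eq:dbrakke}
\int\phi\,(\ee_{n+1}-\ee_n)\le h\int\Big[(\ee_nI-2A_n):D(2\phi\xi-\nabla\phi)+2\phi\,\xi\cdot A_n\xi\Big]dx+Ch^{3/2}E_0 .
\end{equation}
The constant and the smallness of $h$ depend only on bounds for finitely many derivatives of $\phi$ and $\xi$.
\end{lem}

\begin{lem}\label{lem:trace}
Let $\psi\in C^\infty(\T)$ and $f_n=\psi u^n$. Then
\[
\int\psi^2A_n=\int\nabla P_{h/2}f_n\otimes\nabla P_{h/2}f_n+r_n,\qquad
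\int\psi^2\ee_n=\frac1h\langle f_n,(1-P_h)f_n\rangle+r_n',
\]
where $h\sum_{nh\le T}(|r_n|+|r'_n|)\lesssim|\log h|^{1/2}$ for each $T$.
\end{lem}

We turn to the monotonicity formula. Let $\gamma$ be the standard Gaussian measure on $\R^d$, let $L=-\Delta+y\cdot\nabla$, and let
\[
Q_sf(y)=e^{-sL}f(y)=\int f\big(e^{-s}y+\sqrt{1-e^{-2s}}\,z\big)\,d\gamma(z),\qquad
\cF_s(U)=\frac1s\langle U,(1-Q_s)U\rangle .
\]
Fix a \emph{center} $(x_0,N)\in\T\times\mathbb N$. Counting steps backwards from $N$, define
\[
U_k(y)=u^{N-k}(x_0+\sqrt{2kh}\,y),\qquad W_k(y)=v^{N-k}(x_0+\sqrt{2kh}\,y),\qquad s_k=\tfrac12\log\big(1+\tfrac1k\big).
\]
The \emph{Gaussian energy} at scale $k$, for $1\le k<N$, is
\[
\cE_k=\cE_k(x_0,N):=\cF_{s_k}(U_{k+1}).
\]

\begin{lem}[Monotonicity]\label{lem:mono}
For $2\le k<N$,
\begin{equation}\label{eq:mono}
\cD_k:=\cE_k-\cE_{k-1}\ \ge\ \frac1{s_k}\|Q_{s_k/2}(U_k-U_{k+1})\|^2+\|(1-Q_{s_k})U_k\|^2 .
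\end{equation}
Moreover, for $1\le k<N$,
\begin{gather}
2kh\,P_{kh}\ee_{N-k}(x_0)\le\cE_k\le8kh\,P_{kh}\ee_{N-k}(x_0),\label{eq:compare}\\
\sum_{i=1}^kP_{ih}\big[(1-\rho_{N-i})^2\big](x_0)\le4\cE_k,\qquad 1-\rho_N(x_0)\le2\cE_1 .\label{eq:green}
\end{gather}
\end{lem}

This yields an upper density bound. For $nh$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{eq:morrey}
\tau P_\tau\ee_n\lesssim|\log h|\qquad\text{on }\T,\text{ for }0<\tau\le4 .
\end{equation}
Indeed, for $\tau\le h$ this follows from $\ee_n\le1/h$. Otherwise take $k=\lceil\tau/h\rceil$, so that $G_\tau\le2^{d/2}G_{kh}$. At the center $(x,n+k)$, Lemma \ref{lem:mono} gives $\tau P_\tau\ee_n(x)\lesssim\cE_k\le\cE_{n+k-1}\lesssim\int\ee_1\le E_0$.

The next two propositions are the core of the paper. The first says that the Gaussian energy can decay slowly only if it is already small.

\begin{prop}\label{prop:key}
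There are $C_*\ge1$ and $c>0$ with the following property. Let $k\ge2$, $N>4k$ and $\lambda,\Lambda\ge0$. Suppose that
\begin{align}
\cE_m(x_0,N)-\cE_{k-1}(x_0,N)&\le\lambda\,\frac{m-k+1}{k}&&\text{for }k\le m\le2k,\label{eq:hypa}\\
\cE_{2k}(x,n)&\le\Lambda&&\text{for }|x-x_0|\le2k\sqrt h,\ N-2k\le n\le N.\label{eq:hypb}
\end{align}
Then $\cE_{k-1}(x_0,N)\le C_*(1+\Lambda)\lambda+C_*e^{-ck}$.
\end{prop}

\begin{prop}[Clearing-out]\label{prop:clear}
There are $\eta_0\in(0,1)$ and $K_0$ with the following property. Let $K\ge K_0$ be an integer and let $N>6K$. If
\[
\cE_{2K}(x,n)\le\eta_0\log K\qquad\text{for }|x-x_0|\le4K\sqrt h,\ N-4K\le n\le N,
\]
then $1-\rho_N(x_0)\le4K^{-\eta_0}$.
\end{prop}

Where this conclusion holds, the scheme is a small perturbation of the heat equation for the phase.

\begin{lem}\label{lem:phase}
Let $\kappa\in(0,1)$ and let $O\subset\T\times(0,\infty)$ be open. Suppose that $1-\rho_n(x)\le h^\kappa$ for $(x,nh)\in O$ and all small $h$. Then on each cylinder $\cC\Subset O$ there is, for small $h$, a real caloric function $\Phi^h$ satisfying \eqref{eq:phase} and $|\nabla\Phi^h|\lesssim|\log h|^{1/2}$.
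\end{lem}

Besides standard measure theory we use two published theorems. The first is due to Jerrard and Soner \cite{JS02}; see also \cite{ABO}. It is local, so it applies on the torus.

\begin{thm}\label{thm:JS}
Let $Y$ be $\T$ or the product of $\T$ with a bounded open interval. Let $f_\varepsilon\in H^1(Y;\R^2)$, $\varepsilon\downarrow0$, be such that the measures
\[
\frac1{\pi|\log\varepsilon|}\Big(\frac12|\nabla f_\varepsilon|^2+\frac{(1-|f_\varepsilon|^2)^2}{4\varepsilon^2}\Big)dx
\]
have bounded mass and converge weakly to $\mathsf m$. Then, along a subsequence, $\frac1\pi Jf_\varepsilon$ converges in the sense of distributions to an integer rectifiable current $\cJ$ of codimension two without boundary in $Y$, and $\|\cJ\|\le\mathsf m$.
\end{thm}

The second is Preiss's theorem \cite{Pr}: a Radon measure $\nu$ is $m$-rectifiable if $\lim_{r\to0}r^{-m}\nu(B_r(x))$ exists and is positive and finite for $\nu$-a.e.\ $x$.

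\section{Proofs of the lemmas and the main result}\label{sec:proofs}

We begin with some facts about the two semigroups. The operator $L$ is self-adjoint on $L^2(\gamma)$, with $\langle f,Lf\rangle=\|\nabla f\|^2$ and spectral gap $1$. By the spectral theorem, $\|(1-Q_s)f\|$ is nondecreasing in $s$, $\cF_s(f)$ is nonincreasing in $s$, and
\begin{equation}\label{eq:spectral}
\|\nabla Q_sf\|\le s^{-1/2}\|f\|,\qquad s\|LQ_sf\|\le\|(1-Q_s)f\|,\qquad\|(1-Q_s)f\|^2\le s\cF_s(f).
\end{equation}
The same statements hold with $P_s$, $-\Delta$ and $E_s$ in place of $Q_s$, $L$ and $\cF_s$. The semigroups are related by
\begin{equation}\label{eq:mehler}
Q_\sigma\big[f(x_0+\sqrt{2ph}\,\cdot)\big](y)=\big(P_{ph(1-e^{-2\sigma})}f\big)\big(x_0+\sqrt{2ph}\,e^{-\sigma}y\big).
\end{equation}
Taking $p=k+1$ and $\sigma=s_k$, we find that the scheme reads
\begin{equation}\label{eq:ouscheme}
W_k=Q_{s_k}U_{k+1},\qquad U_k\cdot W_k=|W_k| .
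\end{equation}
We also note that $2k\le1/s_k\le2k+2$.

\subsection{Proof of the lemmas}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
Let $T_s$ denote either $P_s$ or $Q_s$. Let $U,U'$ be unit vector fields with $U'\cdot T_sU=|T_sU|$, and put $V=U'-U$. Then $V\cdot T_sU\ge0$ pointwise, and therefore
\begin{equation}\label{eq:onestep}
\begin{aligned}
\langle U',T_sU\rangle-\langle U,T_sU\rangle&=\langle V,T_sU\rangle\ge0,\\
\langle U',T_sU'\rangle-\langle U',T_sU\rangle&=\|T_{s/2}V\|^2+\langle V,T_sU\rangle\ge\|T_{s/2}V\|^2 .
\end{aligned}
\end{equation}
This gives \eqref{eq:diss}. Since $u^n$ is a point of $\Sone$ nearest to $v^n$, \eqref{eq:close} follows from the last inequality in \eqref{eq:spectral}. Finally, for a unit vector field $u$, Jensen's inequality gives
\[
1-|P_hu|^2=2\int_0^hP_s|\nabla P_{h-s}u|^2\,ds\ge2h|\nabla P_hu|^2 ,
\]
which is \eqref{eq:grad}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:brakke}]
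Consider the nonnegative kernel
\[
q(x,z)=\frac1hG_h(z)\big(1-u^n(x)\cdot u^{n-1}(x+z)\big).
\]
We have $zG_h=-2h\nabla G_h$ and $z\otimes z\,G_h=4h^2\nabla^2G_h+2hG_hI$. Also $u^n\cdot\nabla v^n=\nabla\rho_n=-h\nabla\ee_n$ almost everywhere; on $\{v^n=0\}$ both $\nabla v^n$ and $\nabla\rho_n$ vanish a.e. The moments of $q$ are therefore
\begin{equation}\label{eq:moments}
\int q\,dz=\ee_n,\qquad\int z\,q\,dz=2h\nabla\ee_n,\qquad\int z\otimes z\,q\,dz=2h\ee_nI+4hA_n .
\end{equation}
For fixed $j\ge0$ and $C$ we have $(|z|+\sqrt h)^je^{C|z|}G_h\lesssim h^{j/2}G_{2h}$. Together with \eqref{eq:close} and $E_{2h}\le E_h$ this yields
\begin{equation}\label{eq:highmoments}
\iint(|z|+\sqrt h)^je^{C|z|}q\lesssim h^{j/2}\Big(\frac1h\|u^n-u^{n-1}\|^2+E_{2h}(u^{n-1})\Big)\lesssim h^{j/2}E_0 .
\end{equation}
The case $j=2$ gives $\int|A_n|\lesssim E_0$.

For small $h$ the map $\Psi(y)=y+2h\xi(y)$ is a diffeomorphism of $\T$. Since $u^{n-1}(y)$ is a unit vector,
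\[
\ee_{n+1}(\Psi(y))\le\frac{1-u^{n-1}(y)\cdot v^{n+1}(\Psi(y))}h=\frac1h\int G_h(\Psi(y)-x)\big(1-u^{n-1}(y)\cdot u^n(x)\big)dx .
\]
Multiply by $\phi(\Psi(y))\det D\Psi(y)$, integrate in $y$, and substitute $y=x+z$. This gives
\[
\int\phi\,\ee_{n+1}\le\iint w\,q\,dz\,dx,\qquad w=\phi(\Psi(y))\det D\Psi(y)\,e^{-z\cdot\xi(y)-h|\xi(y)|^2}.
\]
Taylor expansion at $x$ yields
\begin{align*}
w={}&\phi+z\cdot(\nabla\phi-\phi\xi)+z\otimes z:\Big(\tfrac12\nabla^2\phi-D(\phi\xi)+\tfrac12\phi\,\xi\otimes\xi\Big)\\
&+h\big(2\Div(\phi\xi)-\phi|\xi|^2\big)+O\big((|z|+\sqrt h)^3e^{C|z|}\big).
\end{align*}
By \eqref{eq:highmoments} the remainder contributes $O(h^{3/2}E_0)$. Insert \eqref{eq:moments} in the other terms and integrate the first moment by parts. Apart from $\int\phi\,\ee_n$, the coefficient of $h\ee_n$ is
\begin{multline*}
\big[-2\Delta\phi+2\Div(\phi\xi)\big]+\big[\Delta\phi-2\Div(\phi\xi)+\phi|\xi|^2\big]+\big[2\Div(\phi\xi)-\phi|\xi|^2\big]\\
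=\Div(2\phi\xi-\nabla\phi).
\end{multline*}
The coefficient of $hA_n$ is $-2D(2\phi\xi-\nabla\phi)+2\phi\,\xi\otimes\xi$. This proves \eqref{eq:dbrakke}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trace}]
Write
\begin{align*}
A_n&=-u^n\cdot\nabla^2P_hu^n+u^n\cdot\nabla^2P_h(u^n-u^{n-1}),\\
\ee_n&=\tfrac1h\,u^n\cdot(1-P_h)u^n+\tfrac1h\,u^n\cdot P_h(u^n-u^{n-1}).
\end{align*}
In each line the last term has $L^2$-norm at most $Ch^{-1}\|P_{h/2}(u^n-u^{n-1})\|$. By \eqref{eq:diss} and Cauchy--Schwarz, its contribution to the time sum is $O(E_0^{1/2})$. For an even kernel $K$ and a unit vector field $u$,
\[
\langle\psi u,K*(\psi u)\rangle-\int\psi^2u\cdot K*u=-\frac12\iint K(z)\big(\psi(x+z)-\psi(x)\big)^2u(x)\cdot u(x+z)\,dz\,dx .
\]
For $K=\partial_i\partial_jG_h$ and for $K=G_h/h$ the right-hand side is $O(1)$. It remains to note that $-\langle f,\partial_i\partial_jP_hf\rangle=\langle\partial_iP_{h/2}f,\partial_jP_{h/2}f\rangle$.
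\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mono}]
By \eqref{eq:ouscheme} and \eqref{eq:onestep}, for $k\ge1$,
\begin{equation}\label{eq:mono1}
\cE_k\ge\cF_{s_k}(U_k)+\frac1{s_k}\|Q_{s_k/2}(U_k-U_{k+1})\|^2 .
\end{equation}
For $x\ge0$ we have $1-(1+x)e^{-x}-\frac12(1-e^{-x})^2=e^{-x}(\sinh x-x)\ge0$. Hence the spectral theorem gives
\[
-\partial_s\cF_s(U)=\frac1{s^2}\big\langle U,\big(1-(1+sL)Q_s\big)U\big\rangle\ge\frac1{2s^2}\|(1-Q_s)U\|^2 .
\]
Integrating from $s_k$ to $s_{k-1}$,
\[
\cF_{s_k}(U_k)-\cF_{s_{k-1}}(U_k)\ge\frac12\Big(\frac1{s_k}-\frac1{s_{k-1}}\Big)\|(1-Q_{s_k})U_k\|^2 .
\]
The derivative of $x\mapsto1/\log(1+1/x)$ is at least $1$, because $\log(1+1/x)\le(x^2+x)^{-1/2}$. So $1/s_k-1/s_{k-1}\ge2$. Since $\cF_{s_{k-1}}(U_k)=\cE_{k-1}$, we obtain \eqref{eq:mono}.

For a unit vector field $U$,
\[
\int(1-|Q_sU|)\,d\gamma\le s\cF_s(U)\le\langle U,(1-Q_{2s})U\rangle\le2\int(1-|Q_sU|)\,d\gamma .
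\]
As $\int(1-|W_k|)\,d\gamma=hP_{kh}\ee_{N-k}(x_0)$, this gives \eqref{eq:compare}.

For $k\ge2$ we have $1-|W_k|=|U_k-W_k|$ and $U_k-W_k=(1-Q_{s_k})U_k+Q_{s_k}(U_k-U_{k+1})$. Hence
\begin{equation}\label{eq:pot}
\big\|1-|W_k|\big\|^2\le4\cD_k .
\end{equation}
Also $\|1-|W_1|\|^2\le s_1\cE_1\le\cE_1$. Summation gives the first part of \eqref{eq:green}. For the second part, note that $v^N(x_0)=\int U_1\,d\gamma$. By the spectral gap and \eqref{eq:mono1},
\[
1-\rho_N(x_0)\le1-\Big|\int U_1\,d\gamma\Big|^2\le\frac{s_1}{1-e^{-s_1}}\cF_{s_1}(U_1)\le2\cE_1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:phase}]
Take cylinders $O\Supset\cC_1\Supset\cC_2\Supset\cC_3\Supset\cC_4$. Suppose that $\ee_n\le R^2$ on $\cC_1$, where $1\le R\le h^{(\kappa-1)/2}$. By hypothesis this holds for the largest such $R$. We will improve $R$ on $\cC_4$.

On $\cC_1$ the map $u^n$ is smooth in $x$, and $|\nabla u^n|^2\le2\ee_n$ by \eqref{eq:grad}. Define $v(\cdot,nh+s)=P_su^n$ for $0<s\le h$. At points of $\cC_2$, the values of $u^n$ outside $\cC_1$ affect $v$ and $\nabla v$ only by $O(e^{-c/h})$. We suppress such terms. On $\cC_2$ we then have
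\[
|\nabla v|^2\le2P_s\ee_n\lesssim R^2,\qquad|v-u^n|\lesssim\sqrt hR\le h^{\kappa/2}.
\]
Since $u^n\cdot\nabla u^n=0$, we also have
\[
\big|\nabla|v|^2\big|=2\Big|\int G_s(x-y)\big(v(x,nh+s)-u^n(y)\big)\cdot\nabla u^n(y)\,dy\Big|\lesssim\sqrt hR^2 .
\]
The projection step does not change $v/|v|$, so this map is continuous on $\cC_2$. Write it as $e^{i\theta}$ with $\theta$ continuous; then $u^n=e^{i\theta(\cdot,nh)}$. Between the projection times $v$ is caloric. Consequently, in the sense of distributions on $\cC_2$,
\[
\partial_t\theta-\Delta\theta=F:=\nabla\log|v|^2\cdot\nabla\theta,\qquad|F|\lesssim\sqrt hR^2|\nabla v| .
\]

Let $w(\cdot,t)=\int_0^\infty P_\tau\big[(\mathbf 1_{\cC_2}F)(\cdot,t-\tau)\big]d\tau$. On $\cC_2$ only $\tau<1$ contributes, and $|w|\lesssim\sqrt hR^3$. By Jensen's inequality and \eqref{eq:morrey},
\[
P_{2\tau}(\mathbf 1_{\cC_2}|\nabla v|)\lesssim\min\{R,(|\log h|/\tau)^{1/2}\}.
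\]
Since $|\nabla G_\tau|\lesssim\tau^{-1/2}G_{2\tau}$, splitting the integral at $\tau=h$ gives
\[
|\nabla w|\lesssim\sqrt hR^2\int_0^1\tau^{-1/2}\min\{R,(|\log h|/\tau)^{1/2}\}\,d\tau\lesssim\sqrt hR^2|\log h|^{3/2}.
\]
The function $\Phi^h:=\theta-w$ is caloric on $\cC_2$, and $\|\nabla\theta\|_{L^2(\cC_2)}^2\lesssim|\log h|$ by \eqref{eq:diss}. Interior estimates for the heat equation give
\[
|\nabla\Phi^h|+|\nabla\theta|\lesssim|\log h|^{1/2}+\sqrt hR^2|\log h|^{3/2}\qquad\text{on }\cC_3 .
\]
On $\cC_4$, \eqref{eq:grad} and the Gaussian Poincar\'e inequality yield
\begin{equation}\label{eq:sandwich}
\rho_n^2|\nabla u^n|^2\le\frac{1+\rho_n}2\,\ee_n=\frac{1-|P_hu^{n-1}|^2}{2h}\le P_h\big(\mathbf 1_{\cC_3}|\nabla u^{n-1}|^2\big).
\end{equation}
So, for small $h$, on $\cC_4$ we may replace $R$ by $C|\log h|^{1/2}+h^{\kappa/4}R$.

After a number of repetitions depending only on $\kappa$, we reach $R=C|\log h|^{1/2}$ on a cylinder that still compactly contains $\cC$. One more application gives
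\[
|w|\lesssim\sqrt h|\log h|^{3/2},\qquad|\nabla w|\lesssim\sqrt h|\log h|^{5/2},\qquad 1-\rho_n\lesssim h|\log h| .
\]
Moreover, $\nabla\Phi^h$ and its first derivatives are $O(|\log h|^{1/2})$ near $\overline\cC$. This bounds the first two terms in \eqref{eq:phase}. Both ends of \eqref{eq:sandwich} now equal $|\nabla\Phi^h|^2+O(\sqrt h|\log h|^3)$, which bounds the third.
\end{proof}

\subsection{Proof of Propositions \ref{prop:key} and \ref{prop:clear}}

We identify vector fields with $1$-forms and let $L$ and $Q_\sigma$ act on forms componentwise. Let $\dd^*$ be the adjoint of $\dd$ in $L^2(\gamma)$. On $p$-forms one has $\dd\dd^*+\dd^*\dd=L+p$ and $\dd Q_\sigma=e^{-\sigma}Q_\sigma\dd$; see \cite{Sh}. Hence a $1$-form $\beta$ with components in $H^1(\gamma)$ satisfies
\begin{equation}\label{eq:hodge}
\|\beta\|^2=\|\dd\varphi\|^2+\langle\dd\beta,(L+2)^{-1}\dd\beta\rangle ,
\end{equation}
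where $\dd\varphi$ is the orthogonal projection of $\beta$ onto $\{\dd\varphi:\varphi\in H^1(\gamma)\}$.

\begin{proof}[Proof of Proposition \ref{prop:key}]
The value of $c>0$ may decrease from line to line, and powers of $k$ are absorbed into $e^{-ck}$. Each $W_p$ is smooth with bounded derivatives, and \eqref{eq:grad} gives
\begin{equation}\label{eq:gradW}
|\nabla W_p|^2\le p\,(1-|W_p|^2).
\end{equation}
Abbreviate $s=s_k$, $U=U_k$, $W=W_k$, $Z_\sigma=Q_\sigma U$ and $Z=Z_s$. By \eqref{eq:hypa} we have $\cD_k\le\lambda/k$. Since $Z-W=Q_{s/2}Q_{s/2}(U_k-U_{k+1})$, the estimates \eqref{eq:mono}, \eqref{eq:spectral} and \eqref{eq:pot} imply
\begin{equation}\label{eq:list}
\begin{gathered}
\|U-Z\|^2+\big\|1-|W|\big\|^2\lesssim\lambda/k,\qquad\|LW\|^2\lesssim k\lambda,\\
\|Z-W\|^2\lesssim\lambda/k^2,\qquad\|\nabla(Z-W)\|^2\lesssim\lambda/k .
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 1: Reduction to the current $j:=W\times\nabla W$.}
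For $x\ge0$ we have $1-e^{-x}\lesssim xe^{-2x}+(1-e^{-x})^2$. Therefore
\[
\cE_{k-1}\le\cF_s(U)\lesssim\|\nabla Z\|^2+s^{-1}\|U-Z\|^2\lesssim\|\nabla W\|^2+\lambda .
\]
Pointwise,
\[
|\nabla W|^2=|j|^2+\tfrac14\big|\nabla|W|^2\big|^2+(1-|W|^2)|\nabla W|^2 .
\]
By \eqref{eq:gradW} and \eqref{eq:list}, the last term has integral $O(\lambda)$. So does the middle term, because $L(1-|W|^2)=2|\nabla W|^2-2W\cdot LW$ and hence
\[
\big\|\nabla|W|^2\big\|^2=2\int(1-|W|^2)\big(|\nabla W|^2-W\cdot LW\big)\,d\gamma\lesssim\lambda .
\]

Fix a smooth function $f$ on $[0,\infty)$ with $f(r)=1/r$ for $r\ge\frac14$. On $\R^2$ consider the forms $\alpha=f(|w|^2)\,w\times\dd w$ and $\omega=\dd\alpha$. The form $\omega$ vanishes for $|w|\ge\frac12$. Put
\[
\tilde j=W^*\alpha=f(|W|^2)\,j,\qquad J_p=W_p^*\omega ,
\]
so that $\dd\tilde j=J_k$. Since $|\tilde j-j|\lesssim(1-|W|^2)|\nabla W|$, we have $\|\tilde j-j\|^2\lesssim\lambda$. Altogether,
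\begin{equation}\label{eq:step1}
\cE_{k-1}\lesssim\|\tilde j\|^2+\lambda .
\end{equation}
For later use, \eqref{eq:gradW} and \eqref{eq:list} give, for $k\le p\le2k$,
\begin{equation}\label{eq:J}
|J_p|\lesssim k\,(1-|W_p|)^2,\qquad\int|J_k|\,d\gamma\lesssim\lambda,\qquad\|J_k\|^2\lesssim k\lambda .
\end{equation}

\medskip\noindent\emph{Step 2: The exact part of $\tilde j$.}
The scheme gives an exact formula for the divergence of
\[
\hat j:=\frac1s\int_0^sZ_{s-\sigma}\times\nabla Z_\sigma\,d\sigma .
\]
Let $\varphi\in C_c^\infty(\R^d)$. Symmetrize under $\sigma\mapsto s-\sigma$ and integrate by parts. The terms with two gradients cancel, and
\begin{align*}
\langle\hat j,\nabla\varphi\rangle&=\frac1{2s}\int_0^s\big\langle\varphi,\ Z_{s-\sigma}\times LZ_\sigma+Z_\sigma\times LZ_{s-\sigma}\big\rangle\,d\sigma\\
&=\frac1{2s}\int_0^s\frac d{d\sigma}\big\langle\varphi,Z_\sigma\times Z_{s-\sigma}\big\rangle\,d\sigma
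=\frac1s\langle\varphi,Z\times U\rangle=\frac1s\langle\varphi,(Z-W)\times U\rangle .
\end{align*}
The last equality uses $W\times U=0$. The identity extends to $\varphi\in H^1(\gamma)$. Taking $\varphi$ of mean zero, we obtain $|\langle\hat j,\nabla\varphi\rangle|\lesssim\sqrt\lambda\,\|\nabla\varphi\|$ from \eqref{eq:list} and the spectral gap.

To compare $\hat j$ with $j$, write
\[
Z_{s-\sigma}\times\nabla Z_\sigma-j=Z_{s-\sigma}\times\nabla(Z_\sigma-W)+(Z_{s-\sigma}-W)\times\nabla W .
\]
Here $\|\nabla(Z_\sigma-Z)\|=\|\nabla Q_\sigma(1-Q_{s-\sigma})U\|\le\sigma^{-1/2}\|U-Z\|$. Also $\|Z_{s-\sigma}-Z\|\le\|U-Z\|$ and $|\nabla W|\le\sqrt k$. Averaging in $\sigma$ and using \eqref{eq:list} gives $\|\hat j-j\|\lesssim\sqrt\lambda$. So the projection of $\tilde j$ onto exact forms has norm $O(\sqrt\lambda)$, and \eqref{eq:hodge} yields
\[
\|\tilde j\|^2\lesssim\lambda+\langle J_k,(L+2)^{-1}J_k\rangle .
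\]

Let $\sigma_m=\frac12\log(m/k)$. For $k\le m\le2k$ this number lies between $\frac{m-k}{4k}$ and $\frac{m-k}{2k}$. We have $(x+2)^{-1}\lesssim\int_0^{\sigma_{2k}}e^{-\sigma x}d\sigma$ for $x\ge0$, and $\langle J_k,Q_\sigma J_k\rangle$ is nonnegative and nonincreasing in $\sigma$. Hence
\[
\langle J_k,(L+2)^{-1}J_k\rangle\lesssim\frac1k\sum_{m=k}^{2k-1}\langle J_k,Q_{\sigma_m}J_k\rangle .
\]
By \eqref{eq:J}, the term $m=k$ contributes $O(\lambda)$. In the other terms we replace the second factor $J_k$ by the Jacobian $J_m$ of the earlier iterate:
\begin{equation}\label{eq:split}
\|\tilde j\|^2\lesssim\lambda+|I_1|+|I_2| ,
\end{equation}
where
\[
I_1=\frac1k\sum_{k<m<2k}\langle J_k,Q_{\sigma_m}J_m\rangle,\qquad I_2=\frac1k\sum_{k<m<2k}\langle J_k,Q_{\sigma_m}(J_m-J_k)\rangle .
\]

\medskip\noindent\emph{Step 3: Estimate of $I_1$.}
Let $x=x_0+\sqrt{2kh}\,y$. By \eqref{eq:J}, \eqref{eq:mehler} and \eqref{eq:green},
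\[
\frac1k\sum_{k<m<2k}Q_{\sigma_m}|J_m|(y)\lesssim\sum_{i=1}^kP_{ih}\big[(1-\rho_{N-k-i})^2\big](x)\le4\cE_k(x,N-k).
\]
For $|y|\le\sqrt k$ this is at most $4\Lambda$, by monotonicity and \eqref{eq:hypb}. For all $y$ the middle sum is at most $k$, and $\gamma(|y|>\sqrt k)\lesssim e^{-ck}$. Using \eqref{eq:J} again,
\begin{equation}\label{eq:I1}
|I_1|\lesssim\Lambda\lambda+e^{-ck}.
\end{equation}

\medskip\noindent\emph{Step 4: Estimate of $I_2$.}
Fix $m$ with $k<m<2k$, and put $i=m-k$ and $\sigma=\sigma_m/2$. Let $k<p\le m$. With $W^\tau=W_{p-1}+\tau(W_p-W_{p-1})$, the homotopy formula for the closed form $\omega$ reads
\[
J_p-J_{p-1}=\dd\beta_p,\qquad\beta_p=\int_0^1\omega_{W^\tau}\big(W_p-W_{p-1},\dd W^\tau\big)\,d\tau .
\]
In particular,
\begin{equation}\label{eq:beta}
|\beta_p|\lesssim|W_p-W_{p-1}|\,\big(|\nabla W_p|+|\nabla W_{p-1}|\big).
\end{equation}

To estimate the first factor, write
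\[
W_p-W_{p-1}=Q_{s_p}(U_{p+1}-U_p)+\int_{s_p}^{s_{p-1}}LQ_\tau U_p\,d\tau .
\]
Since $s_{p-1}-s_p\lesssim p^{-2}$, \eqref{eq:mono} and \eqref{eq:spectral} give
\begin{equation}\label{eq:dW}
\|W_p-W_{p-1}\|^2\lesssim\cD_p/k .
\end{equation}

For the second factor, let $k\le p\le m$ and $|y|\le\sqrt k$. Then $x=x_0+\sqrt{2ph}\,e^{-\sigma}y$ satisfies $|x-x_0|\le2k\sqrt h$. The time
\[
\tau=ph(1-e^{-2\sigma})=ph\big(1-\sqrt{k/m}\big)
\]
lies in $[ih/4,ih]$, so $G_\tau\le2^dG_{ih}$. By \eqref{eq:grad}, \eqref{eq:mehler}, \eqref{eq:compare} and \eqref{eq:hypb},
\begin{equation}\label{eq:morreyW}
Q_\sigma|\nabla W_p|^2(y)\le2ph\,P_\tau\ee_{N-p}(x)\lesssim\frac ki\,\cE_i(x,N-p+i)\le\frac{k\Lambda}i .
\end{equation}
For $|y|>\sqrt k$ we use only $|\beta_p|\lesssim\sqrt k$.

Apply Cauchy--Schwarz under $Q_\sigma$ to \eqref{eq:beta}. With \eqref{eq:dW} and \eqref{eq:morreyW} we obtain
\[
\|Q_\sigma\beta_p\|\lesssim(\Lambda\cD_p/i)^{1/2}+e^{-ck}.
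\]
Let $B=\sum_{p=k+1}^m\beta_p$, so that $J_m-J_k=\dd B$. By \eqref{eq:hypa} we have $\sum_{p=k+1}^m\cD_p\le2\lambda i/k$, and hence
\[
\|Q_\sigma B\|\lesssim(\Lambda\lambda\,i/k)^{1/2}+e^{-ck}.
\]
The commutation rule and \eqref{eq:spectral} now give
\begin{align*}
|\langle J_k,Q_{2\sigma}\dd B\rangle|&=e^{2\sigma}\big|\langle\dd Q_{\sigma/2}\tilde j,\ \dd Q_{\sigma/2}Q_\sigma B\rangle\big|\\
&\lesssim\sigma^{-1}\|\tilde j\|\,\|Q_\sigma B\|\lesssim\|\tilde j\|\,(\Lambda\lambda\,k/i)^{1/2}+e^{-ck},
\end{align*}
where we used $\sigma\ge i/8k$ and, in the error term, $\|\tilde j\|\lesssim\sqrt k$. Since $\frac1k\sum_{i<k}(k/i)^{1/2}\le2$,
\begin{equation}\label{eq:I2}
|I_2|\lesssim\|\tilde j\|\,(\Lambda\lambda)^{1/2}+e^{-ck}.
\end{equation}

\medskip\noindent\emph{Conclusion.}
Insert \eqref{eq:I1} and \eqref{eq:I2} in \eqref{eq:split}. Young's inequality gives $\|\tilde j\|^2\lesssim(1+\Lambda)\lambda+e^{-ck}$, and \eqref{eq:step1} finishes the proof.
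\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:clear}]
Put $a=1/(32C_*)$ and $\eta_0=a/4$. Define
\[
B(k)=\log\big(1+(kK^{-3/4})^a\big),\qquad\Omega_k=\{(x,n):|x-x_0|\le2k\sqrt h,\ N-2k\le n\le N\}.
\]
The barrier $B$ is increasing and satisfies
\begin{equation}\label{eq:barrier}
kB'(k)=a\big(1-e^{-B(k)}\big)\le a\min\{1,B(k)\}.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\cE_k\le B(k)\quad\text{on }\Omega_k,\qquad\text{for all integers }\sqrt K\le k\le2K .
\end{equation}
For $k\ge K$ this follows from the hypothesis and monotonicity, since $B(K)\ge\eta_0\log K$.

We proceed by downward induction. Let $\sqrt K+1\le k\le K$ and assume \eqref{eq:claim} for $k,\dots,2K$. Suppose that $\cE_{k-1}>B(k-1)$ at some center in $\Omega_{k-1}$. Put $\Lambda=B(2k)$ and $\lambda=2a\min\{1,\Lambda\}$. At this center, for $k\le m\le2k$,
\[
\cE_m-\cE_{k-1}\le B(m)-B(k-1)\le a\min\{1,\Lambda\}\log\frac m{k-1}\le\lambda\,\frac{m-k+1}k .
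\]
So \eqref{eq:hypa} holds. The centers that occur in \eqref{eq:hypb} lie in $\Omega_{2k}$, so \eqref{eq:hypb} holds as well. We have $(1+\Lambda)\lambda\le4a\Lambda$, and \eqref{eq:barrier} gives $\Lambda\le4B(k-1)$. Proposition \ref{prop:key} therefore yields
\[
B(k-1)<16aC_*B(k-1)+C_*e^{-ck}=\tfrac12B(k-1)+C_*e^{-ck}.
\]
But $B(k-1)\ge\frac12K^{-\eta_0}$ and $k\ge\sqrt K$, so this is impossible for large $K$. This proves \eqref{eq:claim}.

Finally, by \eqref{eq:green} and monotonicity, $1-\rho_N(x_0)\le2B(\lceil\sqrt K\rceil)\le4K^{-\eta_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We pass to subsequences without relabeling, and write $\mu_t(\phi)=\int\phi\,d\mu_t$.

\medskip\noindent\emph{Step 1: Compactness and a dual form of Brakke's inequality.}
By Lemma \ref{lem:brakke} with $\xi=0$, for every smooth $\phi\ge0$ the sequence $\ell^{-1}\int\phi\,\ee_n-C(\phi)nh$ is nonincreasing in $n$. As in \cite{Il93}, Helly's theorem and a diagonal argument give a subsequence with $\mu_t^h\rightharpoonup\mu_t$ for all $t\ge0$. Put $\mu=\mu_t\,dt$.

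The matrix fields equal to $\ell^{-1}A_n$ on $[(n-1)h,nh)$ are bounded in $L^\infty_tL^1_x$. We may assume that they converge weakly to a symmetric matrix-valued measure, which charges no time slice. Lemma \ref{lem:trace} and the inequality $xe^{-x}\le1-e^{-x}$ show that this measure is positive semidefinite and that its trace is at most $\mu$. We write it as $\sA\mu$ and put $\sS=I-2\sA$. Then $\mu$-a.e.
\begin{equation}\label{eq:S}
\sA\ge0,\qquad\tr\sA\le1,\qquad\sS\le I,\qquad\tr\sS\ge d-2 .
\end{equation}

Let $\phi\ge0$ and $\xi$ be smooth on $\T\times[0,\infty)$. Apply \eqref{eq:dbrakke} to $\phi(\cdot,nh)$ and $\xi(\cdot,nh)$, sum over $n$, and divide by $\ell$. The errors add up to $O(\sqrt h)$. In the limit, for all $0\le t_1<t_2$,
\begin{equation}\label{eq:dual}
\mu_t(\phi)\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big[\partial_t\phi+\sS:D(2\phi\xi-\nabla\phi)+2\phi\,\xi\cdot\sA\xi\Big]d\mu_t\,dt .
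\end{equation}
Take $\phi=1$, $t_1=0$ and $\xi$ of compact support. Replacing $\xi$ by its real multiples gives
\[
\Big|\int\sS:D\xi\,d\mu\Big|^2\le2\mu_0(\T)\int|\xi|^2\,d\mu .
\]
So there is $H\in L^2(\mu;\R^d)$ such that, for a.e.\ $t$,
\begin{equation}\label{eq:firstvar}
\int\sS:DX\,d\mu_t=-\int H\cdot X\,d\mu_t\qquad\text{for all }X\in C^1(\T;\R^d).
\end{equation}
Inserting this in \eqref{eq:dual} and using the density of smooth fields, we obtain, for \emph{every} $\xi\in L^2(\mu;\R^d)$,
\begin{equation}\label{eq:dual2}
\mu_t(\phi)\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big[\partial_t\phi+\nabla\phi\cdot H-2\phi\,H\cdot\xi+2\phi\,\xi\cdot\sA\xi\Big]d\mu_t\,dt .
\end{equation}

\medskip\noindent\emph{Step 2: The vorticity set.}
Let $\eta=\eta_0/200$ and define
\begin{equation}\label{eq:Sigma}
\Sigma=\big\{(x,t):t>0,\ (t-s)P_{t-s}\mu_s(x)\ge\eta\ \text{ for all }s\in[0,t)\big\}.
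\end{equation}
For fixed $s$ the expression in \eqref{eq:Sigma} is continuous on $\{t>s\}$. Hence $\Sigma$ is relatively closed.

Let $(x_0,t_0)\notin\Sigma$ with $t_0>0$. There are $s<t_0$ and a compact neighborhood of $(x_0,t_0)$ in $\{t>s\}$ on which that expression is less than $\eta$. The convergence $\mu^h_s\rightharpoonup\mu_s$ and \eqref{eq:compare} show that, for small $h$ and $(x,nh)$ in this neighborhood,
\[
\cE_k(x,n)\le8\eta\ell,\qquad k=n-\lfloor s/h\rfloor-1 .
\]
Take $K=\lfloor h^{-1/4}\rfloor$. For small $h$ we have $k\ge2K$ and $8\eta\ell\le\eta_0\log K$. Also $K\sqrt h\to0$. By monotonicity and Proposition \ref{prop:clear}, $1-\rho_n\le h^{\eta_0/5}$ on a smaller neighborhood. Thus Lemma \ref{lem:phase} applies on every cylinder compactly contained in the complement of $\Sigma$.

By \eqref{eq:morrey}, locally uniformly in $t>0$ and for $0<r\le1$,
\begin{equation}\label{eq:upper}
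r^2P_{2r^2}\mu_t\lesssim1,\qquad\mu_t(B_r(x))\lesssim r^{d-2}.
\end{equation}
Since $G_{r^2}(z)=2^{d/2}e^{-|z|^2/8r^2}G_{2r^2}(z)$, the region $|z|>Rr$ contributes at most $Ce^{-R^2/8}$ to $r^2P_{r^2}\mu_{t-r^2}(x)$ for small $r$. Let $\chi$ be a smooth cutoff function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $0\le\chi\le1$. Put
\[
\phi_{x,r}(y)=r^2G_{r^2}(y-x)\,\chi\big(|y-x|/Rr\big).
\]
If $R\ge1$ is large, locally uniformly in $t$, then for small $r$
\begin{equation}\label{eq:lowerpast}
\mu_{t-r^2}(\phi_{x,r})\ge\eta/2\qquad\text{for all }x\in\Sigma_t .
\end{equation}
In particular $\mu_{t-r^2}(B_{2Rr}(x))\gtrsim r^{d-2}$ for $x\in\Sigma_t$. So a $4Rr$-separated subset of $\Sigma_t$ has at most $Cr^{2-d}$ points. Hence $\Hd(\Sigma_t)<\infty$ for every $t>0$.

\medskip\noindent\emph{Step 3: The Jacobians.}
Put $\varepsilon=2\sqrt h$. By \eqref{eq:grad},
\begin{equation}\label{eq:GL}
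\frac12|\nabla v^n|^2+\frac{(1-\rho_n^2)^2}{4\varepsilon^2}\le\frac12\,\ee_n ,
\end{equation}
and $2\pi|\log\varepsilon|/\ell\to1$. Let $\bar v$ be affine in time on each interval $[(n-1)h,nh]$, with end values $v^n$ and $v^{n+1}$. For $t$ in this interval, Lemma \ref{lem:basic} gives
\begin{equation}\label{eq:vbar}
\|\bar v(t)-u^n\|^2\le hE_0,\qquad\|\nabla\bar v(t)\|^2\le E_0,\qquad\int_0^\infty\|\partial_t\bar v\|^2\,dt\le E_0 .
\end{equation}
So Theorem \ref{thm:JS} applies to $\bar v$ on each time slice and on bounded space-time slabs.

Let $t_h\to t$, $t_h'\to t'$ and $\delta>0$. On $\T\times(-\delta,2\delta)$ consider
\[
f_h(x,s)=\bar v\big(x,\ t_h+g(s/\delta)(t_h'-t_h)\big),\qquad g(r)=\min\{1,\max\{0,r\}\}.
\]
By \eqref{eq:vbar}, its normalized energy is at most $C(\delta+|t_h'-t_h|/\delta)$. For a smooth $(d-2)$-form $\zeta$ on $\T$, Stokes' theorem gives
\[
\int_{\T}\big(J\bar v(t_h')-J\bar v(t_h)\big)\wedge\zeta=\pm\int_{\T\times(0,\delta)}Jf_h\wedge\dd\zeta .
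\]
The last integrand vanishes for $s\notin[0,\delta]$. We may therefore insert a cutoff function in $s$ and apply Theorem \ref{thm:JS}. Optimizing in $\delta$,
\begin{equation}\label{eq:holder}
\limsup_{h\to0}\Big|\int_{\T}\big(J\bar v(t_h')-J\bar v(t_h)\big)\wedge\zeta\Big|\lesssim\|\dd\zeta\|_\infty|t'-t|^{1/2}.
\end{equation}

Choose the subsequence so that $J\bar v(t)$ converges for all rational $t\ge0$. By \eqref{eq:holder}, $\frac1\pi J\bar v(t_h)$ converges whenever $t_h\to t$. The limit $\cJ_t$ depends only on $t$ and satisfies the H\"older estimate in (iv). For $t_h=h\lfloor t/h\rfloor$ we have $\bar v(t_h)=v^h(t)$. So \eqref{eq:GL} and Theorem \ref{thm:JS} show that $\cJ_t$ is an integral cycle with $\|\cJ_t\|\le\mu_t$.

\medskip\noindent\emph{Step 4: The diffuse part.}
By \eqref{eq:vbar} we may assume that, weakly in $L^2_{\rm loc}$,
\[
\ell^{-1/2}\,\bar v\times\nabla\bar v\rightharpoonup b,\qquad\ell^{-1/2}\,\bar v\times\partial_t\bar v\rightharpoonup b_0 .
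\]
The space-time exterior derivative of $\bar v\times\dd\bar v$ is $2J\bar v$. By Theorem \ref{thm:JS}, it tends to zero after division by $\ell^{1/2}$. Hence $b$ is curl-free and $\partial_tb=\nabla b_0$.

We claim that $b_0=\Div b$. The computation is the one behind \cite[Lemma 2.10(ii)]{LY}. On $((n-1)h,nh)$ we have $u^n\times\partial_t\bar v=h^{-1}u^n\times P_hu^n$, because $u^n\times v^n=0$. For smooth $\varphi$, antisymmetry gives
\begin{align*}
\frac1h\int\varphi\,u^n\times P_hu^n&=-\frac1{2h}\iint G_h(z)\big(\varphi(x+z)-\varphi(x)\big)\,u^n(x)\times u^n(x+z)\,dz\,dx\\
&=-\int\nabla\varphi\cdot(u^n\times\nabla v^{n+1})+O(1).
\end{align*}
The differences $u^n-\bar v$ and $\nabla v^{n+1}-\nabla\bar v$ are $O(\sqrt{hE_0})$ in $L^2$ of any bounded slab, by \eqref{eq:vbar} and \eqref{eq:diss}. Integrating against a test function in time and dividing by $\ell^{1/2}$ proves the claim. Thus $\partial_tb=\nabla\Div b=\Delta b$, and $b$ is smooth on all of $\T\times(0,\infty)$.

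Let $\cC$ be a cylinder compactly contained in the complement of $\Sigma$, and apply Lemma \ref{lem:phase} on a slightly larger one. There $\ee_n\lesssim|\log h|$ and $\bar v\times\nabla\bar v=\nabla\Phi^h+o(1)$. The fields $\ell^{-1/2}\nabla\Phi^h$ are caloric and uniformly bounded, so they converge to $b$ uniformly on $\cC$. By \eqref{eq:phase}, $\ell^{-1}\ee_n\to|b|^2$ uniformly on $\cC$. Since $\Sigma_t$ is a Lebesgue null set, this proves (i). Since $\|\cJ_t\|$ is singular with respect to Lebesgue measure, it also completes (iv).

If the energy in $\cC$ stays bounded, then $\nabla\Phi^h$ is bounded in $L^2_{\rm loc}(\cC)$ by \eqref{eq:phase}. After subtracting multiples of $2\pi$, the caloric functions $\Phi^h$ are precompact in $C^\infty_{\rm loc}(\cC)$. This completes (iii).

Where $v^n\ne0$ we have $A_n=\rho_n\nabla u^n\otimes\nabla u^n+h\nabla^2\ee_n$. The last term tends to zero in the sense of distributions. Therefore
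\begin{equation}\label{eq:Aoff}
\sA\mu=b\otimes b\,dx\,dt\qquad\text{outside }\Sigma .
\end{equation}

\medskip\noindent\emph{Step 5: The lower density bound.}
We transfer \eqref{eq:lowerpast} from time $t-r^2$ to time $t$. By \eqref{eq:dual2} with $\xi=0$, the distribution
\[
\phi\mapsto\int(\partial_t\phi+\nabla\phi\cdot H)\,d\mu
\]
is a nonnegative Radon measure $\mathsf d$ on $\T\times(0,\infty)$. For time-independent $\phi\ge0$, the function $t\mapsto\mu_t(\phi)-\int_0^t\mu_\tau(\nabla\phi\cdot H)\,d\tau$ is nonincreasing. Its distributional derivative is minus the time marginal of $\phi\,\mathsf d$. So for all $0<s<t$,
\begin{equation}\label{eq:loss}
\mu_s(\phi)-\mu_t(\phi)\le\int_{\T\times[s,t]}\phi\,d\mathsf d+\int_{\T\times[s,t]}|\nabla\phi|\,|H|\,d\mu .
\end{equation}

Let $\mathsf m=\mathsf d+|H|^2\mu$ and $\mathcal P_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$. Define
\[
\mathcal Z=\Big\{(x,t):\limsup_{r\to0}r^{2-d}\mathsf m(\mathcal P_r(x,t))>0\Big\}.
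\]
We claim that $\Hd(\mathcal Z_t)=0$ for a.e.\ $t$. It suffices to consider the part of $\mathcal Z$ in a compact time interval on which the upper limit exceeds some $\delta>0$. By Vitali's lemma, for each $j$ this part is covered by sets $\mathcal P_{5r_i}(x_i,t_i)$ with $r_i\le2^{-j}$ and $\sum r_i^{d-2}\le C/\delta$. The function
\[
t\mapsto\sum_{i:\,|t-t_i|<25r_i^2}r_i^{d-2}
\]
has integral $50\sum r_i^d\le C4^{-j}/\delta$. So it tends to zero for a.e.\ $t$ as $j\to\infty$, which proves the claim. By \eqref{eq:upper}, also $\mu_t(\mathcal Z_t)=0$ for such $t$.

Let $(x,t)\in\Sigma\setminus\mathcal Z$ and put $m(r)=r^{2-d}\mathsf m(\mathcal P_{2Rr}(x,t))$, so that $m(r)\to0$. We have $\phi_{x,r}\lesssim r^{2-d}$, $|\nabla\phi_{x,r}|\lesssim r^{1-d}$ and $\mu(\mathcal P_{2Rr})\lesssim r^d$. Thus \eqref{eq:loss} and Cauchy--Schwarz give
\[
\mu_{t-r^2}(\phi_{x,r})-\mu_t(\phi_{x,r})\lesssim m(r)+m(r)^{1/2}\to0 .
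\]
Together with \eqref{eq:lowerpast}, this shows that
\begin{equation}\label{eq:lower}
\liminf_{r\to0}r^2P_{r^2}\mu_t(x)\ge\frac\eta2,\qquad\liminf_{r\to0}r^{2-d}\mu_t(B_r(x))>0 .
\end{equation}
As $b$ is smooth, the same holds for $\nu_t$. By \eqref{eq:upper} and \eqref{eq:lower}, for a.e.\ $t$ the measures $\nu_t$ and $\Hd\llcorner\Sigma_t$ are mutually absolutely continuous.

\medskip\noindent\emph{Step 6: Rectifiability.}
We follow the strategy of \cite{AS97}. Fix $t$ such that \eqref{eq:S} and \eqref{eq:firstvar} hold at time $t$, $H\in L^2(\mu_t)$ and $\Hd(\mathcal Z_t)=0$. For $\mu_t$-a.e.\ $x$ there is $M_x<\infty$ with
\[
\int_{B_r(x)}|H|\,d\mu_t\le M_x\,\mu_t(B_r(x))\qquad\text{for }r<\tfrac12 .
\]
Let $g$ be smooth and nonincreasing, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Put $V(r)=\int g(|y-x|/r)\,d\mu_t(y)$, and test \eqref{eq:firstvar} with $X(y)=g(|y-x|/r)(y-x)$. By \eqref{eq:S},
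\[
(d-2)V(r)-rV'(r)\le\int\sS:DX\,d\mu_t\le rM_xV(r).
\]
So $e^{M_xr}r^{2-d}V(r)$ is nondecreasing. Letting $g\uparrow\mathbf 1_{[0,1)}$, we see that the $(d-2)$-dimensional density $\vartheta_t(x)$ of $\mu_t$, and hence of $\nu_t$, exists and is finite.

At such a point, $r^2P_{r^2}\mu_t(x)\to\vartheta_t(x)/4\pi$. So \eqref{eq:lower} gives $\vartheta_t\ge2\pi\eta\ge\eta$ at $\nu_t$-a.e.\ point. By Preiss's theorem $\nu_t$ is rectifiable, and Step 5 then yields $\nu_t=\vartheta_t\,\Hd\llcorner\Sigma_t$.

At $\nu_t$-a.e.\ $x$ there is an approximate tangent plane $E$, the constant $M_x$ is finite, and $x$ is a Lebesgue point of $\sS$ with respect to $\mu_t$. Blowing up \eqref{eq:firstvar} at $x$ gives
\[
\int_E\sS(x):DX\,d\Hd=0\qquad\text{for all }X\in C_c^1(\R^d;\R^d).
\]
Choose $X(y)=\zeta(y)(y\cdot\mathbf n)\,w$ with $\mathbf n\perp E$ and $w\in\R^d$. It follows that $\sS(x)\mathbf n=0$. The remaining $d-2$ eigenvalues of $\sS(x)$ are at most $1$ and add up to at least $d-2$, by \eqref{eq:S}. Hence
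\begin{equation}\label{eq:Aon}
\sS=\Pi,\qquad2\sA=I-\Pi\qquad\nu_t\text{-a.e.}
\end{equation}

\medskip\noindent\emph{Step 7: Brakke's inequality.}
Since $b$ is curl-free, $\Div(|b|^2I-2b\otimes b)=-2b\Div b$. Testing \eqref{eq:firstvar} away from $\Sigma_t$ and using \eqref{eq:Aoff}, we find
\[
H|b|^2=-2b\Div b\qquad\text{a.e.\ outside }\Sigma .
\]
Subtracting the diffuse part from \eqref{eq:firstvar} and using \eqref{eq:Aon} shows that $H$ is the generalized mean curvature of $\nu_t$ for a.e.\ $t$.

On $\Sigma$ write $H^\top=\Pi H$ and $H^\perp=H-H^\top$. For $a>0$, choose in \eqref{eq:dual2}
\[
\xi=H^\perp+aH^\top\quad\text{on }\Sigma,\qquad\xi=\tfrac12H\quad\text{outside }\Sigma ,
\]
and let $t_1>0$. Since $\Div b=0$ a.e.\ on $\{b=0\}$, the complement of $\Sigma$ contributes
\[
\int_{t_1}^{t_2}\!\!\int\Big[\partial_t\phi\,|b|^2-2(\nabla\phi\cdot b)\Div b-2\phi(\Div b)^2\Big]dx\,dt
\]
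to the right-hand side. This equals $\int\phi|b|^2dx\big|_{t_1}^{t_2}$, because $\partial_tb=\nabla\Div b$. The diffuse part thus cancels exactly, and we are left with
\[
\nu_t(\phi)\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big[\partial_t\phi+\nabla\phi\cdot H-\phi|H^\perp|^2-2a\phi|H^\top|^2\Big]d\nu_t\,dt .
\]
Taking $\phi=1$ and $a\to\infty$ shows that $H^\top=0$. The inequality then becomes \eqref{eq:brakke}. This proves (ii) and the theorem.\qed

\section{The case of a smooth flow}\label{sec:smooth}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
(a) We use the squared distance function, as in \cite{Lin,JS99,LY}. Fix $T'<T$. Let $\phi\ge0$ be smooth on $\T\times[0,T']$, equal to $\frac12\dist^2(\cdot,\Gamma_t)$ near $\Gamma_t$ and positive elsewhere. By \cite[Theorem 3.2 and Lemma 3.7]{AS96}, as recalled in \cite[\S2.3]{LY}, near $\Gamma_t$ we have
\[
\nabla^2\phi\le I,\qquad\partial_t\phi-\Delta\phi\le-2+C\phi .
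\]
In view of \eqref{eq:S}, it follows that
\[
\partial_t\phi-\sS:\nabla^2\phi=\partial_t\phi-\Delta\phi+2\sA:\nabla^2\phi\le C\phi
\]
near $\Gamma_t$. The same bound holds elsewhere, since there $\phi$ is bounded from below.

We have $\mu_0(\phi)=0$. So \eqref{eq:dual} with $\xi=0$ and Gronwall's lemma give $\mu_t(\phi)=0$ for all $t\le T'$. Thus $\spt\mu_t\subset\Gamma_t$ and $b=0$. The upper bound for $\mu_t$ follows from \eqref{eq:upper}. If $x\notin\Gamma_t$, then $(t-s)P_{t-s}\mu_s(x)\to0$ as $s\uparrow t$, so $x\notin\Sigma_t$.

(b) The integral cycle $\cJ_t$ is supported in $\Gamma_t$. By the constancy theorem it has a constant integer multiplicity on each component. These integers depend continuously on $t$, by Theorem \ref{thm:main}(iv). Hence $\cJ_t=[\Gamma_t]$ and $\nu_t\ge\Hd\llcorner\Gamma_t$. As $\Sigma_t$ is closed and carries $\nu_t$, it contains $\Gamma_t$.

(c) Let $H_\Gamma$ be the mean curvature vector of $\Gamma_t$. Its tangential divergence is $-|H_\Gamma|^2$. Testing the first variation of $\mu_t=\nu_t$ with a smooth extension of $H_\Gamma$ gives $\int H\cdot H_\Gamma\,d\mu_t=\int|H_\Gamma|^2d\mu_t$ for a.e.\ $t$. By Cauchy--Schwarz and (b),
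\[
\int|H|^2\,d\mu_t\ge\int|H_\Gamma|^2\,d\mu_t\ge\int_{\Gamma_t}|H_\Gamma|^2\,d\Hd=-\frac d{dt}\Hd(\Gamma_t).
\]
So \eqref{eq:brakke} with $\phi=1$ shows that $\mu_t(\T)-\Hd(\Gamma_t)$ is nonincreasing on $(0,T)$. Its limit as $t\downarrow0$ is at most $\mu_0(\T)-\Hd(\Gamma_0)=0$. Together with the lower bound in (b), this gives $\mu_t=\Hd\llcorner\Gamma_t$.
\end{proof}

\section{Appendix: construction of initial conditions}

Let $\Gamma_0$ be the boundary of a smooth, compact, oriented, embedded hypersurface in $\T$. Near $\Gamma_0$ let $u^0=e^{i\theta}$, where $\theta$ is the angle in the normal planes, measured from the conormal of the hypersurface. Extend $u^0$ so that its phase makes one full turn across a thin neighborhood of the hypersurface and is constant elsewhere. For the appropriate sense of rotation, $u^0$ is smooth off $\Gamma_0$ and
\[
\tfrac12\dd(u^0\times\dd u^0)=\pi[\Gamma_0],\qquad|\nabla u^0|\le\frac1{\dist(\cdot,\Gamma_0)}+C .
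\]
We check that any map with these properties satisfies the hypotheses of Theorem \ref{thm:smooth}(c).

Fix $z\in\R^d$. The set $\{\dist(\cdot,\Gamma_0)\le2|z|\}$ has measure at most $C|z|^2$. From any point outside it, the segment in direction $z$ of length $|z|$ stays at distance more than $|z|$ from $\Gamma_0$. Hence
\[
\int|u^0(x+z)-u^0(x)|^2dx\le C|z|^2+\int_{\{\dist(\cdot,\Gamma_0)>|z|\}}|z\cdot\nabla u^0|^2\,dx .
\]
The average of $|z\cdot\nabla u^0|^2$ over the directions of $z$ is $|z|^2|\nabla u^0|^2/d$. Moreover,
\[
\int_{\{\dist(\cdot,\Gamma_0)>r\}}|\nabla u^0|^2\le2\pi\Hd(\Gamma_0)\log_+\frac1r+C,\qquad\int|z|^2G_h(z)\,dz=2dh .
\]
It follows that $E_h(u^0)\le\pi|\log h|\,\Hd(\Gamma_0)+C$. So \eqref{eq:data} holds and $\mu_0(\T)\le\Hd(\Gamma_0)$.

Since $u^0\in W^{1,p}$ for $p<2$, we have $v^1\times\nabla v^1\to u^0\times\nabla u^0$ in $L^1$. Therefore $\cJ_0=[\Gamma_0]$. The inequality $\|\cJ_0\|\le\mu_0$ now forces $\mu_0=\Hd\llcorner\Gamma_0$. For these data the limit in Theorem \ref{thm:smooth} does not depend on the subsequence, so $\mu^h_t\rightharpoonup\Hd\llcorner\Gamma_t$ as $h\downarrow0$ for every $t<T$.

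\end{document}
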